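# Fekete polynomials have at least logarithmically many real zeros: a disproof of the Baker–Montgomery conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baker and Montgomery conjectured in 1990 that the Fekete polynomial of almost every fundamental discriminant $D$ has $\asymp\log\log|D|$ zeros in $(0,1)$. We disprove this unconditionally. For every $\varepsilon>0$, all but a proportion $\varepsilon$ of these polynomials have $\gg_\varepsilon\log|D|$ zeros in $(0,1)$. The same holds for prime conductors. The proof uses critical multiplicative chaos and its derandomization.

## 1. Introduction

For a fundamental discriminant $D$, let $N_D$ be the number of zeros in $(0,1)$ of the Fekete polynomial
$$F_D(z)=\sum_{k=1}^{|D|-1}\chi_D(k)z^k .$$
Fekete observed that $N_D=0$ implies $L(s,\chi_D)>0$ for $0<s<1$. Baker and Montgomery [BM] proved that $N_D$ exceeds any fixed bound for almost all $D$. They conjectured (see [KLM, Conjecture 1.1]) that
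$$N_D\asymp\log\log|D|\quad\text{for almost all }D .$$
The analogous conjecture for primes appears in [CGPS].

**Previous results.** Write $\log_j$ for the $j$-fold iterated logarithm. To my knowledge, the best lower bound is that of Klurman, Lamzouri and Munsch [KLM]: $N_D\gg\log_2D/\log_4D$ for almost all $D>0$. They prove the same bound for sign changes of character sums and for zeros of theta functions. Their method detects real zeros of $L'(s,\chi_D)$, and Lamzouri and Nath [LN] showed that there are typically at most $\log_2|D|\log_3|D|$ of these in $[1/2,1]$.

For random completely multiplicative signs, Gou and Xu [GX] obtained $\gg\log_2x$ sign changes of the partial sums up to $x$, almost surely. The general upper bound for Fekete polynomials is $N_D\ll\sqrt{|D|}$ [BEK].

**New results.**

**Theorem 1.** *For every $\varepsilon>0$ there are $c,x_0>0$ such that the following holds whenever $x_0\le x\le X$. For all but a proportion $\varepsilon$ of the fundamental discriminants $|D|\le X$, the polynomial $F_D$ changes sign at least $c\log x$ times in $(0,1-1/x)$. The same holds for $\sum_{k<q}(\frac kq)z^k$, for all but a proportion $\varepsilon$ of the odd primes $q\le X$.*

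Take $x=X$. It follows that for any function $\omega\to\infty$,
$$N_D\ge\frac{\log|D|}{\omega(|D|)}\qquad\text{for almost all }D .$$
So the conjectured estimate holds only on a set of density zero, both among discriminants and among primes.

**Corollary 2.** *With the same quantifiers, each of the following has at least $c\log x$ sign changes, outside a set of proportion (or probability) $\varepsilon$:*

1. *the sequence $\sum_{k\le N}\chi_D(k)$, $N\le x$, and its analogue for Legendre symbols;*
2. *the theta function $t\mapsto\sum_k\chi_D(k)e^{-\pi k^2t/D}$ on $(0,\infty)$, for $0<D\le X$;*
3. *the partial sums up to $x$ of a random completely multiplicative function with independent uniform signs at the primes.*

Both statements come from one general theorem. A *model* is a completely multiplicative function $\mathbb X$ whose values $\mathbb X(p)\in\{0,\pm1\}$ are independent and symmetric, with $\mathbb P(\mathbb X(p)=0)\le1/p$.

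**Theorem 3.** *For every $\varepsilon>0$ there are $c,x_0>0$ with the following property. Let $x\ge x_0$ and $\kappa\in\{1,2\}$. Let $f:\mathbb N\to\{0,\pm1\}$ be a random completely multiplicative function such that, for some model $\mathbb X$,*
$$|\mathbb Ef(k)-\mathbb E\mathbb X(k)|\le x^{-11}\qquad(k\le x^{10}).\tag{H}$$
*Then the following holds with probability at least $1-\varepsilon$. For every real sequence $(c_k)$ with $|c_k|\le k$, and with $c_k=f(k)$ for $k\le x$, the function $\sum_kc_k\exp(-(ks)^\kappa)$ changes sign at least $c\log x$ times in $2/x<s<1$.*

Theorem 3 is optimal up to a factor $\log\log x$:

**Proposition 4.** *For any model, almost surely $\sum_k\mathbb X(k)e^{-ks}$ has $O(\log x\log\log x)$ zeros in $[1/x,1]$ as $x\to\infty$.*

I do not prove a new upper bound for $N_D$ itself.

**Method and credit.** Put $s=e^{-u}$ and divide the sum in Theorem 3 by $e^{u/2}$. The spectral density of the resulting function of $u$ is essentially a critical multiplicative chaos, as in Harper [H1]. We show that little of the spectrum lies near frequency $0$, and that the function is spread out in $u$. The Hardy–Littlewood–Selberg comparison of $|\int g|$ with $\int|g|$ then gives a positive density of sign changes.

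The starting point is the work of Hamdan, Leung and Wong [HLW] on Hecke eigenvalues. They handle the non-stationary chaos of a real family by restarting the underlying random walk at scale $\log(1/|t|)$. They also adapt Harper's derandomization [H2] to a family without exact orthogonality. Both ideas are used in Sections 4 and 5. A related decomposition for the random model appears in [AGH].

The test function in Section 6 follows Harper's barrier-adjusted Perron integral [H3]. We weight it by a derivative martingale (compare [DRSV]), which gives a lower bound with probability close to $1$. All the chaos estimates we need are proved below.

## 2. Set-up

Until Section 7, $x$ is large and $f$ satisfies (H). Implied constants do not depend on $f$ or on the model. "In the model" means that $f$ is replaced by $\mathbb X$. We write $\|\cdot\|_\nu$ for probabilistic norms and $\|\cdot\|_{L^\nu}$ for Lebesgue norms. Put
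$$T=\log x,\quad n=\lfloor\log T\rfloor,\quad m=n-\lceil10\log n\rceil,\quad y=\exp(e^m),\quad K=\frac T{\log y}\asymp n^{10},\quad I=[1,2].$$

An integer is *rough* if all its prime factors exceed $y$. Each integer is the product of its $y$-smooth part and its rough part. Let $\mathcal R$ be the set of squarefree rough integers up to $x$. By Mertens' theorem, $\sum_{k\le x,\ k\text{ rough}}1/k\ll K$.

For $j\ge0$ let $\mathcal P_j=\{p:e^{j-1}<\log p\le e^j\}$. The prime number theorem and partial summation give
$$\sum_{p\in\mathcal P_j}\frac1p=1+O(e^{-j}),\qquad \sum_{z<p\le z'}p^{-1-i\tau}\ll\frac{|\tau|+|\tau|^{-1}}{\log z}\quad(z\ge2,\ \tau\ne0).\tag{1}$$
Define
$$L_{r,j}(t)=\prod_{r<i\le j}\ \prod_{p\in\mathcal P_i}\big(1-f(p)p^{-1/2-it}\big)^{-1},\qquad Z_{r,j}=\log|L_{r,j}|,$$
and write $L_j=L_{-1,j}$, $Z_j=Z_{-1,j}$ and $Y_j=Z_{j-1,j}$. The prime $p$ contributes to these logarithms the amount
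$$\ell_p(t)=\frac{f(p)\cos(t\log p)}{\sqrt p}+\frac{f(p)^2\cos(2t\log p)}{2p}+O(p^{-3/2}).\tag{2}$$

A *polynomial* is a finite sum $Q(f)=\sum\alpha_kf(k)$ with deterministic coefficients. Its *size* is the larger of $\sum|\alpha_k|$ and the greatest index $k$. Size is submultiplicative, and (H) gives
$$|\mathbb EQ(f)-\mathbb EQ(\mathbb X)|\le1/x\quad\text{if $Q$ has size at most }x^{10}.\tag{3}$$

Let $M(t)$, $R(t)$ and $R_0(t)$ be the sums of $f(k)k^{-1/2-it}$ over, respectively, the $y$-smooth $k\le x^{1/n}$, the rough $k\le x$, and $k\in\mathcal R$.

Let $\phi(u)=e^{-u/2}\exp(-e^{-\kappa u})$, so that $0\le\phi\le1$. Its Fourier transform
$$\hat\phi(t)=\int\phi(u)e^{-itu}du=\kappa^{-1}\Gamma\big((\tfrac12+it)/\kappa\big)$$
never vanishes and decays exponentially. Let $\mathcal N$ be the set of integers with $y$-smooth part at most $x^{1/n}$ and rough part at most $x$. Put
$$h(u)=\sum_{k\in\mathcal N}\frac{f(k)}{\sqrt k}\phi(u-\log k),\qquad\text{so that}\qquad\hat h=\hat\phi MR .$$

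The two main estimates are as follows. In both, $x$ is large in terms of $\varepsilon$.

**Proposition A.** *With probability at least $1-\varepsilon$,*
$$\int_{\mathbb R}|\hat h(t)|^2\big(1+|t|^{-1/4}\big)\,dt\ll_\varepsilon Tn^{-1/2}.$$

**Proposition B.** *With probability at least $1-\varepsilon$, we have $\|h\|_{L^{4/3}}\gg_\varepsilon T^{3/4}n^{-1/4}$.*

We shall often use some crude bounds.

**Lemma 1.** *Fix an even integer $\nu \ge 2$. Let $Q=\sum\alpha_k\mathbb X(k)$, where $|\alpha_k|\le k^{-1/2}$ and $\alpha$ is supported on $x$-smooth integers.*

*(a) We have $\|Q\|_\nu\le T^{O(1)}$. If $\alpha$ is supported on rough integers, then $\|Q\|_\nu\le K^{O(1)}$.*

*(b) If $\alpha$ is supported on integers whose $y$-smooth part exceeds $x^{1/n}$, then $\|Q\|_\nu\le e^{-n^3}$. In particular, $\|M(t)-L_m(t)\|_\nu\le e^{-n^3}$ in the model.*

*(c) In the model, $\|R(t)-R_0(t)\|_4\le K^{O(1)}e^{r-m}$ if $r\ge1$ and $e^{-r}\le|t|\le e^r$.*

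*Proof.* Since $\mathbb E\mathbb X(k)\ge0$ for all $k$, an even moment cannot decrease when the coefficients are replaced by nonnegative majorants. Suppose that $|\alpha_k|\le\gamma(k)$, where $\gamma$ is completely multiplicative, $0\le\gamma(p)\le0.8$, and $\gamma(p)=0$ for $p>x$. Then
$$\|Q\|_\nu\le\Big\|\prod_p(1-\gamma(p)\mathbb X(p))^{-1}\Big\|_\nu\le\exp\Big(O\Big(\sum_p\gamma(p)^2\Big)\Big).$$
This proves (a). The argument also works conditionally on the set $\{p:\mathbb X(p)=0\}$.

For (b), take $\gamma(p)=p^{-1/2+1/\log y}$ for $p\le y$ and $\gamma(p)=p^{-1/2}$ for $y<p\le x$. Then $|\alpha_k|\le e^{-K/n}\gamma(k)$, so $\|Q\|_\nu\le e^{-K/n}T^{O(1)}$.

For (c), write
$$R-R_0=\sum_{d\in\mathcal R}\frac{\mathbb X(d)\sigma_d}{d^{1/2+it}},\qquad\sigma_d=\sum_{\substack{1<l\le\sqrt{x/d}\\ l\text{ rough}}}\frac{\mathbb X(l)^2}{l^{1+2it}}.$$
Summing first over the largest prime factor of $l$ and using (1), we get $\sigma_d\ll K(e^{r-m}+\Sigma)$, where $\Sigma=\sum_{p>y,\ \mathbb X(p)=0}1/p$. Also $\|\Sigma\|_4\le\sum_{p>y}p^{-5/4}\ll e^{-m}$. Now apply the conditional form of (a). ∎

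## 3. Deduction of the theorems

### Proof of Theorem 3

Put $\eta=n^{-1/4}$, $T'=T-T/n$, $\Omega=[0,T']$ and
$$g(u)=\sum_k\frac{c_k}{\sqrt k}\phi(u-\log k)=e^{-u/2}\sum_kc_k\exp\big(-(ke^{-u})^\kappa\big).$$
It suffices to find $\gg_\varepsilon T$ sign changes of $g$ in $\Omega$. Assume the conclusions of Propositions A and B, each with $\varepsilon/3$. Constants may now depend on $\varepsilon$. By Plancherel, $\|h\|_{L^2}\ll\eta T^{1/2}$.

*Step 1: $g$ is close to $h$ on $\Omega$.* For $u\in\Omega$, the terms $k>x$ of $g-h$ contribute $\ll\sum_{k>x}k\exp(-ke^{T/n}/x)\ll1/x$. The terms $k\le x$ do not depend on the choice of $(c_k)$. Their sum has mean square $\ll e^{-2n^3}$, by Lemma 1(b) and (3). Hence, with probability $1-o(1)$, we have $\|g-h\|_{L^2(\Omega)}\le1$ for every admissible $(c_k)$.

*Step 2: $h$ is negligible outside $\Omega$.* There are three ranges.

- For $u<0$ we have $h(u)\ll e^{-u/2}\exp(-e^{-u})$.
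- On $[T',T+2T/n]$, Hölder's inequality bounds the $L^{4/3}$ norm by $(3T/n)^{1/4}\|h\|_{L^2}=o(\eta T^{3/4})$.
- For $u>T+2T/n$, Lemma 1(a) and (3) give $\mathbb Eh(u)^2\le T^{O(1)}e^{-(u-T-T/n)}$. So the $L^{4/3}$ norm on this range is at most $1$ with probability $1-o(1)$.

Therefore $\|g\|_{L^{4/3}(\Omega)}\gg\eta T^{3/4}$ and $\|g\|_{L^2(\Omega)}\ll\eta T^{1/2}$. Since $\|g\|_{L^{4/3}}^2\le\|g\|_{L^1}\|g\|_{L^2}$, we get
$$\|g\|_{L^1(\Omega)}\ge c_1\eta T,\qquad c_1=c_1(\varepsilon)>0 .$$

*Step 3: counting sign changes.* For a constant $H\ge1$ and $0\le u\le T'-H$, let
$$J_1(u)=\frac1H\Big|\int_u^{u+H}g\Big|,\qquad J_2(u)=\frac1H\int_u^{u+H}|g| .$$
Averaging over $[u,u+H]$ is a Fourier multiplier whose squared modulus is at most $\min(1,4/(Ht)^2)\ll|Ht|^{-1/4}$. By Proposition A and Step 1,
$$\|J_1\|_{L^2}\ll H^{-1/8}\eta T^{1/2}+1 .$$
Fix $H=H(\varepsilon)$ so large that $\int J_1\le c_1\eta T/4$. For large $x$ we also have
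$$\int J_2\ge\|g\|_{L^1(\Omega)}-\sqrt{2H}\,\|g\|_{L^2(\Omega)}\ge\tfrac34c_1\eta T .$$

Let $\mathcal S$ be the set of $u \in [0,T'-H]$ such that $g$ changes sign in $(u,u+H)$. Outside $\mathcal S$ we have $J_1=J_2$. Thus
$$\tfrac12c_1\eta T\le\int_{\mathcal S}J_2\le|\mathcal S|^{1/2}\|g\|_{L^2(\Omega)}\ll|\mathcal S|^{1/2}\eta T^{1/2},$$
so $|\mathcal S|\gg T$. Each sign change accounts for measure at most $H$ in $\mathcal S$, and the theorem follows. ∎

### Proof of Theorem 1 and Corollary 2

We apply Theorem 3 with $x_1=x^{1/50}$ in place of $x$.

*Discriminants.* The standard orthogonality relation ([GS, Lemma 4.1]; see also [KLM, Lemma 3.1]) implies that the average of $\chi_D(k)$ over fundamental discriminants $|D|\le X$ is
$$\mathbf 1_{k=\square}\prod_{p\mid k}\frac p{p+1}+O\big(k^{1/2}X^{-1/2}\big).$$
So $f=\chi_D$ satisfies (H) with $\mathbb P(\mathbb X(p)=0)=1/(p+1)$. Discard the discriminants $|D|\le x_1$, and take $\kappa=1$, $c_k=\chi_D(k)\mathbf 1_{k<|D|}$ and $z=e^{-s}$.

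*Primes.* Selberg's sieve [MV, §3.2] provides real weights $\lambda_l$ for $l\le X^{1/4}$, with $\lambda_1=1$ and $|\lambda_l|\le1$, such that $\varpi(q)=(\sum_{l\mid q}\lambda_l)^2$ satisfies $\sum_{q\le X}\varpi(q)\ll X/\log X$. For primes $q>X^{1/4}$ we have $\varpi(q)=1$.

Choose an odd integer $q\le X$ with probability proportional to $\varpi(q)$. The normalizing sum is $\asymp X/\log X$. Let $f(p)$ be the Jacobi symbol $(\frac pq)$ if $p\nmid q$, and an independent uniform sign if $p\mid q$.

Write $k=dl^2$ with $d$ squarefree. Then $\mathbb Ef(k)=\mathbb E(\frac dq)$, which is $1$ if $d=1$. If $d>1$, then $q\mapsto(\frac dq)\mathbf 1_{q\text{ odd}}$ is a non-principal character modulo $4d$. Expanding $\varpi$ then gives $\mathbb Ef(k)\ll kX^{-1/2}\log X$. So (H) holds for the model with uniform signs.

Each prime $X^{1/4}<q\le X$ is chosen with probability $\gg1/\pi(X)$, and for such $q$ we have $f(k)=(\frac kq)$ for all $k\le x_1$. The exceptional primes therefore have proportion $O(\varepsilon)$. This proves Theorem 1.

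*Corollary 2.* For theta functions take $\kappa=2$. For partial sums $S(N)=\sum_{k\le N}f(k)$, apply Theorem 3 to the coefficients of $(1-z)\sum_{N\le x_1}S(N)z^N$. Then apply Descartes' rule of signs to $\sum_{N\le x_1}S(N)z^N$. ∎

## 4. Three tools

Let $\psi$ be the probability density proportional to $(\sin3z/3z)^{2n^2}$. Its Fourier transform is supported in $[-6n^2,6n^2]$, and
$$\int_{|z|>1}\psi\le e^{-2n^2}.\tag{4}$$
For measurable $\Phi:\mathbb R^d\to[0,1]$, put $\Phi^\circ=\Phi*\psi^{\otimes d}$. This operation commutes with tensor products.

**Lemma 2 (derandomization).** *Let $\mathbf Z$ be a vector of $d\le4n$ variables, each of the form $Z_{r,j}(t)$ with $j\le m$. Let $Q$ be a polynomial of size at most $x^5$ with $\|Q(\mathbb X)\|_2\le e^{n^2}$. Then $\mathbb E[\Phi^\circ(\mathbf Z)Q]$ differs from its value in the model by $O(e^{-n^2})$.*

*Proof.* By Bernstein's inequality, every partial derivative of $\Phi^\circ$ of order $i$ is bounded by $(6n^2)^i$. Let $k=n^8$, and let $\Pi$ be the Taylor polynomial of $\Phi^\circ$ at $0$ of degree $k-1$. Then
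$$|\Phi^\circ(\mathbf z)-\Pi(\mathbf z)|\le\frac1{k!}\Big(6n^2\sum_i|z_i|\Big)^k .$$

As $f(p)\in\{0,\pm1\}$, we can write $\ell_p(t)=\alpha_pf(p)+\beta_pf(p^2)$ exactly, with $\alpha_p\ll p^{-1/2}$ and $\beta_p\ll1/p$. So each coordinate $Z$ of $\mathbf Z$ is a polynomial of size at most $y^2$. Hence $\Pi(\mathbf Z)$ and $Z^{2k}$ have size at most $y^{4k}\le x$. In particular, (3) applies to $\Pi(\mathbf Z)Q$.

In the model, Khintchine's inequality gives $\|Z\|_{2k}\ll\sqrt{kn}+n\ll n^{9/2}$. By (3) the same holds for $f$. In both settings the Taylor remainder therefore has $2$-norm at most $(Cn^{15/2}/k)^k\le e^{-k}$, and $\|Q\|_2\ll e^{n^2}$. The Cauchy–Schwarz inequality finishes the proof. ∎

**Lemma 3 (tilted increments).** *Work in the model. Let $1\le r<j$, with $r$ real, and put $\theta_j=e^{r-j}$. Suppose that either*

*(i) $e^{-r}\le|t|\le e^r$ and $V_j=2Y_j(t)-1$; or*

*(ii) $t,t'\in I$, $|t-t'|\ge e^{-r}$ and $V_j=2Y_j(t)+2Y_j(t')-2$.*

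*Then $\mathbb Ee^{V_j}=e^{O(\theta_j)}$. Under the probability measure $\mathbb P^*$ with density proportional to $e^{V_j}$, the variable $\xi_j=1-Y_j(t)$ satisfies*
$$\mathbb E^*\xi_j=O(\theta_j),\qquad\operatorname{Var}^*\xi_j=\tfrac12+O(\theta_j),\qquad\mathbb P^*(|\xi_j|>s)\ll e^{-s}.$$
*In case (ii) the same holds for $\xi_j'=1-Y_j(t')$, and $\mathbb E^*\xi_j\xi_j'=O(\theta_j)$.*

*Proof.* Write $C_p=\cos(t\log p)$ and $D_p=\cos(2t\log p)$. In case (ii) define $C_p',D_p'$ in the same way from $t'$. In case (i) set them to $0$.

The primes remain independent under $\mathbb P^*$. By (2), up to errors $O(p^{-3/2})$, the prime $p$ contributes

- $(D_p+D_p'+2(C_p+C_p')^2)/p$ to $\log\mathbb Ee^{V_j}$, apart from the constant $-1$ or $-2$ in $V_j$;
- $(D_p/2+2C_p(C_p+C_p'))/p$ to $\mathbb E^*Y_j(t)$;
- $C_p^2/p$ to the variance, and $C_pC_p'/p$ to the covariance.

We have $2C_p^2=1+D_p$ and, in case (ii), $2C_pC_p'=\cos((t-t')\log p)+\cos((t+t')\log p)$. Summing over $\mathcal P_j$ with (1) gives the moment estimates. The tail bound follows from Hoeffding's inequality, since $\ell_p\ll p^{-1/2}$. ∎

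When several blocks $\mathcal P_j$ are tilted at once they remain independent. We use the same notation $\mathbb P^*$ in that case. The proof of the next lemma follows an argument of Denisov, Sakhanenko and Wachtel [DSW].

**Lemma 4 (ballot bound).** *Let $\xi_1,\dots,\xi_k$ be independent, with $\mathbb E\xi_i=O(e^{-i})$, $\operatorname{Var}\xi_i=\frac12+O(e^{-i})$ and $\mathbb P(|\xi_i|>s)\ll e^{-s}$. Put $W_i=\xi_1+\dots+\xi_i$. For $A\ge1$,*
$$p_k:=\mathbb P\big(A+W_i+i^{1/4}\ge0\text{ for all }i\le k\big)\ll A/\sqrt k .$$

*Proof.* After increasing $A$ by $O(1)$ we may assume $\mathbb E\xi_i=0$. Let $\tau$ be the first time the inequality fails, and let $\sigma=\min(\tau,k)$.

For large $k$ we have $\mathbb EW_k^2\asymp k$ and $\mathbb EW_k^4\ll k^2$, so $\mathbb EW_k^+\gg\sqrt k$. Both $W_k^+$ and $\mathbf 1_{\tau>k}$ are increasing in each $\xi_i$. The Harris inequality therefore gives
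$$\sqrt k\,p_k\ll\mathbb E[W_k^+;\tau>k]\le\mathbb E[A+W_k+k^{1/4};\tau>k].$$

We have $\mathbb EW_\sigma=0$, and $A+W_\tau+\tau^{1/4}\ge-|\xi_\tau|$ on $\{\tau\le k\}$. So the right side is at most
$$A+\mathbb E\sigma^{1/4}+\mathbb E[|\xi_\tau|;\tau\le k]\le A+2\,\mathbb E\sigma^{1/4}+\sum_i\mathbb E(|\xi_i|-i^{1/4})^+\ll A+\sum_{1\le i<k}i^{-3/4}p_i .$$
Thus $\sqrt k\,p_k\ll A+\sum_{i<k}i^{-5/4}(\sqrt i\,p_i)$, which is also trivially true for bounded $k$. Since $\sum i^{-5/4}<\infty$, the discrete Gronwall inequality finishes the proof. ∎

## 5. Proof of Proposition A

### A maximal inequality

Let $S(t)=\sum f(p)p^{-1/2}\cos(t\log p)$, summed over any set of primes with $\log p\le e^j$, where $j\le m$. Suppose that $\sum\cos^2(t\log p)/p\le V$ on an interval $J$, with $V\ge1$. We claim that for $v>0$ and integers $1\le k\le\min(n^2,v^2/2V)$,
$$\mathbb P\Big(\sup_J|S|>v\Big)\ll ke^{-k}\big(1+|J|e^j\big).\tag{5}$$

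By Khintchine's inequality and (3), for $t \in J$,
$$\mathbb ES(t)^{2k}\le2(2k-1)!!\,V^k,\qquad\mathbb ES'(t)^{2k}\le2(2k-1)!!\,(Ce^{j})^{2k}.$$
For fixed $t_0\in J$ we have $\sup_JS^{2k}\le S(t_0)^{2k}+2k\int_J|S|^{2k-1}|S'|$. Hölder's inequality and $(2k-1)!!\ll(2k/e)^k$ give
$$\mathbb E\sup_JS^{2k}\ll(2kV/e)^k\,k\,(1+|J|e^j).$$
Markov's inequality now gives (5).

### The barrier event

Let $b$ be a large constant. Let $\mathcal G$ be the event that both of the following hold:
$$Z_r(t)\le b+\tfrac34r\qquad(1\le r\le m,\ \ 0\le t\le e^{1-r}),\tag{6}$$
$$Z_{r,r+i}(t)\le i+i^{1/4}+3r+b\qquad(1\le r\le m/2,\ \ 1\le i\le m-r,\ \ e^{-r}\le t\le e^r).\tag{7}$$
In each case let $S$ be the corresponding sum of the first terms in (2).

For (6), note that $Z_r\le S+r/2+O(1)$. Apply (5) with $V=r+b$, $v=(r+b)/4$ and $k=\lfloor(r+b)/32\rfloor$. Summing over $r$, we find that (6) fails with probability $O(1/b)$.

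For (7), hypothesis (H) and Markov's inequality give $\sum_{p\le y,\ f(p)=0}1/p\le b/4$ with probability $1-O(1/b)$. On this event $Z_{r,r+i}\le S+b/2$, by (1) and (2). Apply (5) with
$$V=i/2+C,\qquad v=i+i^{1/4}+3r+b/2,\qquad k=\lfloor2v-2V\rfloor\le v^2/2V .$$
Here $|J|e^j\le e^{i+2r}$, so the probability in (5) is $\ll(i+r+b)e^{-2i^{1/4}-4r-b}$. The sum of this over $i$ and $r$ is $O(1/b)$.

Hence $\mathbb P(\mathcal G)=1-O(1/b)$.

### The second moment on $\mathcal G$

Fix $t>0$. Let $r$ be the least positive integer with $e^{-r}\le t\le e^r$, replaced by $m$ if it exceeds $m$. On $\mathcal G$, the pair $(r,t)$ satisfies (6) if $t\le1$, and it satisfies (7) for all $i$ if $r\le m/2$.

Let $\Phi$ be the indicator of these conditions with their right sides increased by $1$. Let $\mathcal G_t$ be the event that they hold with their right sides increased by $2$. By (4),
$$\mathbf 1_{\mathcal G}\le2\Phi^\circ\qquad\text{and}\qquad\Phi^\circ\le\mathbf 1_{\mathcal G_t}+e^{-n^2}.$$
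Lemmas 2 and 1 now give
$$\mathbb E\big[\mathbf 1_{\mathcal G}|M(t)R(t)|^2\big]\le2\,\mathbb E\big[\mathbf 1_{\mathcal G_t}|L_r(t)|^2|L_{r,m}(t)|^2|R(t)|^2\big]+O(1),$$
where the right side is taken in the model. That expectation factors over three independent sets of primes.

- **The factor $L_r$.** If $t\le1$, it contributes $\ll_be^{3r/2}$, by (6). If $t>1$, it contributes $\mathbb E|L_r|^2\ll e^{3r}$, since each local factor has mean square at most $1+3/p+O(p^{-3/2})$.
- **The factor $L_{r,m}$.** By Lemma 3(i), it contributes $\ll e^{m-r}$. If $r\le m/2$, the relaxed form of (7) has tilted probability $\ll(b+r)/\sqrt n$, by Lemmas 3 and 4. We gain this factor as well.
- **The factor $R$.** It always contributes at most $K^{O(1)}$. If $r\le m/2$, it contributes $\ll K$, by Lemma 1(c) and the bound $\mathbb E|R_0|^2\le\sum_{k\in\mathcal R}1/k$.

Recall that $e^mK=T$. Also $K^{O(1)}\sqrt n\le e^{r/10}$ when $r>m/2$. So in every case the last two factors together contribute $\ll_be^{-9r/10}T/\sqrt n$. Since $e^r\ll\max(t,1/t)$, we obtain
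$$\mathbb E\big[\mathbf 1_{\mathcal G}|M(t)R(t)|^2\big]\ll_b\big(t^{-3/5}+t^3\big)\,T/\sqrt n .$$

The function $|\hat h|$ is even, and $(t^{-3/5}+t^3)(1+t^{-1/4})|\hat\phi(t)|^2$ is integrable on $(0,\infty)$. Choose $b$ large in terms of $\varepsilon$ and apply Markov's inequality. ∎

## 6. Proof of Proposition B

Let $a$ be a large fixed integer, and let $x$ be large in terms of $a$. Implied constants depend on $a$ only where indicated.

### The derivative martingale

For $t\in I$, $a\le j\le m$ and $|A-\sqrt a|\le1$, define
$$W_j=j-a-Z_{a,j}(t)=\sum_{a<i\le j}\xi_i,\qquad G_j=e^{a-j}|L_{a,j}(t)|^2=e^{j-a-2W_j},$$
$$U_j=U_j^A=(A+W_j)\,\mathbf 1\{A+W_i\ge i^{1/4}\text{ for all }a\le i\le j\}.$$
Either $U_j=0$, in which case all later $U_i$ vanish, or $U_j\ge j^{1/4}$.

Regard $\Phi=\min(U_m^{\sqrt a},n)/n$ as a function of the vector $(Z_{a,j}(t))_{a<j\le m}$. Put
$$B(t)=n\Phi^\circ,\qquad G(t)=G_m .$$
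Then $0\le B\le n$. The function $\Phi$ is decreasing in each coordinate, so (4) gives
$$\min(U_m^{\sqrt a-1},n)-e^{-n^2}\le B\le\min(U_m^{\sqrt a+1},n)+e^{-n^2}.\tag{8}$$

**Lemma 5.** *In the model,*
$$\text{(a)}\ \ \mathbb E\Big(\int_IGB-\sqrt a\Big)^2\ll a^{3/4},\qquad\text{(b)}\ \ \mathbb E\Big(\int_IGB^2\Big)^2\ll_an,\qquad\text{(c)}\ \ \mathbb E\int_IG^2B^2\ll_ae^{m-m^{1/4}}.$$

*Proof.* Since $\|G\|_2\le T^{O(1)}$, the terms $e^{-n^2}$ in (8) are negligible.

*First moment.* Tilt the blocks $a<j\le m$ as in Lemma 3(i), with $r=1$. Then $\mathbb EG_m=1+O(e^{-a})$. Let $\tau$ be the first $j$ with $A+W_j<j^{1/4}$, and let $\sigma=\min(\tau,m)$. Optional stopping gives
$$A+O(1)=\mathbb E^*(A+W_\sigma)\le\mathbb E^*U_m+\mathbb E^*\sigma^{1/4}.$$
By Lemma 4, $\mathbb P^*(\sigma>a+i)\ll A/\sqrt i$. Hence
$$\mathbb E^*\sigma^{1/4}\ll a^{1/4}+\sum_{i\ge1}i^{-3/4}\min(1,A/\sqrt i)\ll a^{1/4}.$$
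Truncating $U_m$ at $n$ costs at most $\mathbb E^*(A+W_m)^2/n\ll1$. Therefore
$$\mathbb E\int_IGB\ge\sqrt a-O(a^{1/4}).\tag{9}$$

*One-step inequalities.* A prime mark denotes evaluation at a second point $t'\in I$. Let $\mathbb E_{j-1}^*$ denote tilted expectation conditional on the blocks before $\mathcal P_j$. Write $U=U_{j-1}$, $U'=U'_{j-1}$ and $\delta_j=(\theta_j+j^{-2})a^{-1/4}$. We claim that in case (i) of Lemma 3,
$$\mathbb E_{j-1}^*U_j\le(1+C\delta_j)U,\tag{10}$$
and that in case (ii),
$$\mathbb E_{j-1}^*U_jU_j'\le(1+C\delta_j)UU',\qquad\mathbb E_{j-1}^*U_j^3U_j'\le(1+C\delta_j)U^3U'+CUU'.\tag{11}$$

We may assume that $U$ is nonzero, and in case (ii) that $U'$ is nonzero too. They are then at least $(j-1)^{1/4}\ge a^{1/4}$. Put $\tilde\xi=\max(\xi_j,-(j-1)^{1/4})$, and define $\tilde\xi'$ similarly. Then $0\le U_j\le U+\tilde\xi$ and $0\le U_j'\le U'+\tilde\xi'$.

By Lemma 3, each of $\tilde\xi$, $\tilde\xi'$ and $\tilde\xi\tilde\xi'$ has tilted mean $O(\theta_j+j^{-2})$, and all moments of order at most four are $O(1)$. Expanding the products proves (10) and (11).

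*Second moments.* By (10), $\mathbb E[G_r'U_r']\ll A$ for $a\le r\le m$. Pointwise,
$$G_rU_r^3=e^{r-a+2A}\,U_r^3e^{-2U_r}\ll e^{r-a+2A-r^{1/4}}.$$

Suppose that $a\le r\le m$, and that either $|t-t'|\ge e^{-r}$ or $r=m$. Condition on the blocks up to $r$, tilt the later blocks, and iterate (11). This gives
$$\mathbb E[G_mG_m'U_mU_m']+\frac1n\mathbb E[G_mG_m'U_m^3U_m']\ll\mathbb E[G_rU_r^3\,G_r'U_r']\ll Ae^{r-a+2A-r^{1/4}}.\tag{12}$$
For $r=a$ the middle expression equals $A^4$.

We integrate over $(t,t')\in I^2$, using the least admissible $r$.

- The pairs with a given $r>a$ have measure $\ll e^{-r}$. Together they contribute $\ll Ae^{2A-a}\ll1$.
- The pairs with $e^{-a}\le|t-t'|<e^{-a/2}$ contribute $\ll A^4e^{-a/2}\ll1$.
- If $|t-t'|\ge e^{-a/2}$, then Lemma 3(ii) applies to every $j>a$ with $\theta_j=e^{a/2-j}$. Iterating (11) from $U_a=U'_a=A$ then gives the sharper bound $\mathbb E[G_mG_m'U_mU_m']\le A^2(1+O(a^{-1/4}))$.

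Hence $\mathbb E(\int_IGB)^2\le a+O(a^{3/4})$. Together with (9), this proves (a). Part (b) follows from the same integration of (12), since $2U^2U'^2\le U^3U'+UU'^3$. Part (c) is the case $r=m$, $t=t'$ of (12). ∎

### The primes larger than $y$

For $\beta\in L^2(I)$, write $\check\beta(u)=\int_I\beta(t)e^{itu}dt$.

**Lemma 6.** *Let $\beta\in L^2(I)$ be deterministic.*

*(a) For $z\ge y$ and $u\in\mathbb R$, we have $\sum_{p>z}|\check\beta(u\pm\log p)|^2/p\ll\|\beta\|_{L^2}^2/\log z$.*

*(b) Let $Q(t)=\sum_{k\in\mathcal R}\alpha_k\mathbb X(k)k^{-1/2-it}$ and $\tilde Q(t)=\sum_{k\in\mathcal R}\tilde\alpha_k\mathbb X(k)k^{-1/2-it}$, with coefficients in $\{0,1\}$. Put $\mu=\sum_k\alpha_k\tilde\alpha_k/k$. Then*
$$\mathbb E\Big|\int_I\beta\cdot\big(Q\overline{\tilde Q}-\mu\big)\Big|^2\ll K^6e^{-m}\|\beta\|_{L^2}^2 .$$

*Proof.* (a) Chebyshev's bound gives $\sum_{j<\log p\le j+1}1/p\ll1/j$. The claim follows because
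$$\sum_{j\in\mathbb Z}\ \sup_{[u+j,u+j+1]}|\check\beta|^2\ll\int_{\mathbb R}\big(|\check\beta|^2+|\check\beta'|^2\big)\ll\|\beta\|_{L^2}^2 .$$

(b) Expand $Q\overline{\tilde Q}$, and write the two indices as $dk$ and $dl$ with $(k,l)=1$.

The terms with $k=l=1$ differ from $\mu$ by $\sum_d\alpha_d\tilde\alpha_d(\mathbb X(d)^2-1)/d$. Each $d\in\mathcal R$ has at most $K$ prime factors, so $\mathbb P(\mathbb X(d)=0)\le K/y$. The difference therefore has $2$-norm $\ll K^{3/2}y^{-1/2}$, which is acceptable.

For fixed $d$, the other terms contribute $\mathbb X(d)^2/d$ times a sum of the quantities $\mathbb X(kl)(kl)^{-1/2}\check\beta(\log(l/k))$, with $kl>1$ squarefree. By orthogonality and Cauchy–Schwarz, this sum has mean square at most
$$\sum_{\substack{k,l\in\mathcal R\\kl>1}}\frac{\tau(k)\tau(l)}{kl}\,|\check\beta(\log(l/k))|^2,$$
where $\tau$ now denotes the divisor function. Extract one prime factor from $k$ or $l$, and sum over it using (a). The result is
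$$\ll e^{-m}\|\beta\|_{L^2}^2\Big(\sum_{k\in\mathcal R}\frac{\tau(k)}k\Big)^2\ll K^4e^{-m}\|\beta\|_{L^2}^2 .$$
Minkowski's inequality in $d$ finishes the proof. ∎

The functions $G$ and $B$ depend only on the primes up to $y$. Conditioning on those primes, we may take $\beta=GB$ or $\beta=GB^2$ in Lemma 6(b). By Lemma 5(c) and $B\le n$, in both cases
$$\mathbb E\Big|\int_I\beta\cdot\big(Q\overline{\tilde Q}-\mu\big)\Big|^2\ll_aK^6n^2e^{-m^{1/4}}=o(1).\tag{13}$$

### The test function

Define
$$R_1(t)=\sum_{d\in\mathcal R,\ d\le x^{1/3}}\frac{f(d)}{d^{1/2+it}},\qquad P(t)=\sum_{x^{1/3}<p\le x^{2/3}}\frac{f(p)}{p^{1/2+it}},$$
$$v(t)=\frac{B(t)M(t)R_1(t)}{|L_a(t)|^2\,\overline{\hat\phi(t)}}\quad(t\in I),\qquad w(u)=\int_Iv(t)P(t)e^{itu}dt .$$
Note that $1/L_a$ is a polynomial of size $O_a(1)$. We show that $w$ correlates with $h$ and has small $L^4$ norm.

*Correlation.* We have
$$\mathcal J:=\int_{\mathbb R}h\bar w=\int_IB\,|M/L_a|^2\,R\,\overline{R_1P}\,dt .$$
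Work first in the model. By Lemma 1(a,b), we may replace $|M/L_a|^2$ by $e^{m-a}G$ with negligible error. By Lemmas 1 and 5(c) and independence, replacing $R$ by $R_0$ then changes $e^{a-m}\mathcal J$ by $O_a(K^{O(1)}e^{-m/2})=o(1)$ in $2$-norm.

Now apply (13) with $Q=R_0$ and $\tilde Q=R_1P$. This gives
$$\Big\|e^{a-m}\mathcal J-\mu\int_IGB\Big\|_2=o(1),\qquad\mu=\sum_{d\in\mathcal R,\ d\le x^{1/3}}\frac1d\sum_{x^{1/3}<p\le x^{2/3}}\frac1p .$$
Here $\mu\gg K$, because
$$\frac T3\le\sum_{k\le x^{1/3}}\frac1k\le\zeta(2)\prod_{p\le y}\Big(1-\frac1p\Big)^{-1}\sum_{d\in\mathcal R,\ d\le x^{1/3}}\frac1d .$$
By Lemma 5(a),
$$\mathbb E\big|e^{a-m}\mu^{-1}\mathcal J-\sqrt a\big|^2\ll a^{3/4}.\tag{14}$$

After expanding the square, (14) involves integrals over $I$ and $I^2$ of expectations of one or two factors $B$ times a polynomial. That polynomial has size at most $x^5$ and has $2$-norm $T^{O(1)}$ in the model. So Lemma 2 shows that (14) also holds for $f$. By Chebyshev's inequality, with probability $1-O(a^{-1/4})$,
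$$|\mathcal J|\gg_ae^mK=T.\tag{15}$$

*Fourth moment.* We have
$$w(u)=\sum_{x^{1/3}<p\le x^{2/3}}\frac{f(p)}{\sqrt p}\,\check v(u-\log p),$$
and $v$ depends only on the primes up to $x^{1/3}$. In the model, condition on those primes. Apply Khintchine's inequality, and then bound one of the two resulting factors by Lemma 6(a). This gives
$$\mathbb E\|w\|_{L^4}^4\ll\mathbb E\int_{\mathbb R}\Big(\sum_{x^{1/3}<p\le x^{2/3}}\frac{|\check v(u-\log p)|^2}p\Big)^2du\ll\frac1T\,\mathbb E\|v\|_{L^2}^4 .$$
By Lemma 1, then (13) with $Q=\tilde Q=R_1$, and then Lemma 5(b),
$$\mathbb E\|v\|_{L^2}^4\ll_ae^{2m}\,\mathbb E\Big(\int_IGB^2|R_1|^2\Big)^2+1\ll_ae^{2m}K^2n=T^2n .$$
So $\mathbb E\|w\|_{L^4}^4\ll_aTn$ in the model.

To transfer this bound, put $\Lambda=\mathbf 1_IvP$. Then
$$\|w\|_{L^4}^4=2\pi\int_{I^3}\Lambda(t_1)\Lambda(t_2)\overline{\Lambda(t_3)\Lambda(t_1+t_2-t_3)}\,dt_1\,dt_2\,dt_3 .$$
The integrand is a product of four factors $B$ and a polynomial of size at most $x^5$, whose $2$-norm in the model is $T^{O(1)}$. By Lemma 2, $\mathbb E\|w\|_{L^4}^4\ll_aTn$ holds for $f$ as well. Hence $\|w\|_{L^4}\ll_a(Tn)^{1/4}$ with probability at least $1-1/a$.

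Combining this with (15) and Hölder's inequality, we find that with probability $1-O(a^{-1/4})$,
$$\|h\|_{L^{4/3}}\ge\frac{|\mathcal J|}{\|w\|_{L^4}}\gg_aT^{3/4}n^{-1/4}.$$
Taking $a$ large in terms of $\varepsilon$ proves Proposition B. This completes the proofs of Theorems 1 and 3 and Corollary 2. ∎

## 7. Proof of Proposition 4

Let $\Theta(s)=\sum_k\mathbb X(k)e^{-ks}$ for $\Re s>0$, and let $j$ be a large integer. On the circle $|s-e^{-j}|=0.9e^{-j}$,
$$\mathbb E|\Theta(s)|^2\le\sum_{d\ge1}\Big(\sum_{l\ge1}e^{-dl^2\Re s}\Big)^2\ll je^j .$$
So the mean of $|\Theta|^2$ on this circle is at most $j^3e^j$, except with probability $O(j^{-2})$.

For the centre, condition on $\mathbb X(p)$ for all $p\notin(e^j,2e^j]$. The terms $k>e^{2j}$ contribute $O(1)$, so
$$\Theta(e^{-j})=\text{constant}+\sum_{e^j<p\le2e^j}\gamma_p\mathbb X(p)+O(1),\qquad\gamma_p=\sum_{l\le e^j}\mathbb X(l)\exp(-lpe^{-j}).$$
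With $\lambda=pe^{-j}\in(1,2]$, we have $\gamma_p\ge e^{-\lambda}\big(1-\frac1{e^\lambda-1}\big)>1/20$. There are $\gg e^j/j$ such primes. The Kolmogorov–Rogozin inequality therefore gives
$$\mathbb P\big(|\Theta(e^{-j})|\le j^{-2}e^{j/2}\big)\ll j^{-3/2}.$$

By Borel–Cantelli, almost surely neither exceptional event occurs for large $j$. Jensen's formula then shows that $\Theta$ has $O(\log j)$ zeros in the disc $|s-e^{-j}|\le0.7e^{-j}$, which contains $[e^{-j-1},e^{-j}]$. Summing over $j\le\log x$ proves the proposition. ∎
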